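# Integral unimodular quantum representations for all simple Lie algebras, levels and genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gilmer, Masbaum and van Wamelen showed that the SO(3) quantum representations in genus one and two, at roots of unity of prime order, have integral bases in which the invariant form is unimodular. We prove that, after a finite extension of scalars, such bases exist for every simple Lie algebra, every level and every genus. The main step is to show that the corresponding invariants of all closed 3-manifolds are algebraic integers. At prime order $p>2h$ we also give explicit $p$-adic bases in every type and genus.

## 1. Introduction

Let $\mathcal C$ be a modular category over $\overline{\mathbb Q}$, with simple objects $X_i$ (where $X_0=\mathbf 1$), dimensions $d_i$, and $D^2=\sum d_i^2$. Let $(V,Z)$ be its Reshetikhin–Turaev TQFT [Tu]. Put $\tau=D\,Z$, so that $\tau(S^3)=1$. For a connected closed surface $\Sigma$, normalize the perfect gluing pairing $V(\Sigma)\times V(-\Sigma)\to\overline{\mathbb Q}$ by
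$$(Z(M),Z(M'))=\tau(M\cup_\Sigma M').$$
This is the normalization of [GMW]. The framing anomaly is a root of unity, and we suppress its powers throughout.

A *quantum group category* is a modular category that is a full ribbon subcategory of the semisimplified category of tilting modules for $U_q(\mathfrak g)$, with $\mathfrak g$ simple and $q$ a root of unity. This includes the level-$k$ categories of every $\mathfrak g$. It also includes the projective theories $P\mathfrak g$, whose weights lie in the root lattice. The SO(3) theory is $P\mathfrak{sl}_2$.

### Previous results

For SO(3) at prime order, Gilmer [G] showed that the vectors of connected 3-manifolds span a lattice $\mathcal S(\Sigma)$. In [GMW], bases of this lattice were found in genus one and two, and it was shown to be unimodular there. It is not always unimodular in higher genus, and [GMW] raise the possibility of enlarging it to make it so.

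Gilmer and Masbaum [GM] found bases of $\mathcal S(\Sigma)$ and its dual in every genus, and suggested that their "graph-like" structure should extend to other TQFTs. Qazaqzeh [Q] treated the corresponding SU(2) theories. Chen and Le [CL, Ch] constructed lattices for other Lie algebras at prime order, without explicit bases.

These constructions rest on the integrality of $\tau$. To my knowledge, for quantum group categories this was known in three cases:

- at prime order (H. Murakami, Masbaum–Roberts, Masbaum–Wenzl, Takata–Yokota, and Le [Le] for all $\mathfrak g$);
- for $\mathfrak{sl}_2$ at all orders (Beliakova–Chen–Le [BCL], which also gives the history);
- for all $\mathfrak g$ and all orders, but only for integral homology spheres (Habiro–Le [HL]).

Both [BCL] and [HL] note that the method of [BCL] does not extend to higher rank.

### New results

Write $\overline{\mathbb Z}$ for the ring of all algebraic integers.

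**Theorem A.** *For every quantum group category, $\tau(M,\Gamma)\in\overline{\mathbb Z}$ for every closed connected oriented 3-manifold $M$ and every colored framed link $\Gamma\subset M$. More generally, this holds for a modular category if and only if it holds for $M=S^3$.*

**Theorem B.** *Let $\mathcal C$ be a quantum group category. To each connected closed surface $\Sigma$, of any genus and possibly with colored points, one can assign a free $\overline{\mathbb Z}$-lattice $\Lambda(\Sigma)\subset V(\Sigma)$ of full rank such that:*

1. *$\Lambda(\Sigma)$ contains the vector of every connected 3-manifold, with colored tangle, bounded by $\Sigma$.*
2. *Connected cobordisms from $\Sigma$ to $\Sigma'$ map $\Lambda(\Sigma)$ into $\Lambda(\Sigma')$. In particular, the mapping class group preserves $\Lambda(\Sigma)$.*
3. *The pairing $\Lambda(\Sigma)\times\Lambda(-\Sigma)\to\overline{\mathbb Z}$ is unimodular. If $\mathcal C$ is Hermitian, the invariant Hermitian form on $\Lambda(\Sigma)$ is unimodular.*

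*For each $\Sigma$, the representation and the form are defined, in a basis of $\Lambda(\Sigma)$, over the integers of a number field.*

The level-$k$ categories are Hermitian [Ki], as are the SO(3) theories at all odd levels [BHMV]. So Theorem B removes the restrictions on the group, the order and the genus from the unimodularity theorem of [GMW], and provides the enlargement suggested there.

For explicit bases, let $\mathfrak g$ have rank $\ell$ and Coxeter number $h$. Let $p>2h$ be prime, $\zeta$ a primitive $p$-th root of unity, and $\pi=1-\zeta$. The $P\mathfrak g$ category at $q=\zeta$ has a split semisimple model $\mathcal C_0$ over $\mathbb Z_p[\zeta]$, whose reduction modulo $\pi$ is symmetric (see §6).

We have $V(\Sigma_g)=\operatorname{Hom}(\mathbf 1,L^{\otimes g})$, where $L=\bigoplus X_i^*\otimes X_i$ is the Hopf algebra recalled in §3. Let $\mathfrak a\in\mathcal C_0$ be the adjoint module, and make the following choices.

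- Let $j:\mathfrak a\to\mathfrak a^*\otimes\mathfrak a\subset L$ lift the map $x\mapsto\operatorname{ad}x$.
- Let $j_n:\mathfrak a^{\otimes n}\to L$ be the product of $n$ copies of $j$. Pictorially, it consists of $n$ adjoint-colored lollipops through one handle.
- Let $A_n\subset\mathfrak a^{\otimes n}$ be a direct summand whose reduction is complementary to the kernel of $\sum_{\sigma\in\mathfrak S_n}\sigma$. For $n<p$, any summand lifting the symmetric power will do.

**Theorem C.** *Put $\nu=p\ell-\dim\mathfrak g$. For every $g$, the vectors*
$$\pi^{-(n_1+\dots+n_g)/2}\,(j_{n_1}\otimes\dots\otimes j_{n_g})\circ y,\qquad 0\le n_1,\dots,n_g\le\nu,$$
*with $y$ running through a basis of $\operatorname{Hom}_{\mathcal C_0}(\mathbf 1,A_{n_1}\otimes\dots\otimes A_{n_g})$, form a basis of $V(\Sigma_g)$ over $\mathbb Q_p(\zeta,\sqrt\pi)$. Their span over $\mathbb Z_p[\zeta,\sqrt\pi]$ is invariant under the mapping class group, is unimodular for the gluing pairing, and contains the vector of every connected 3-manifold with colored link.*

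For $\mathfrak{sl}_2$, the object $A_n$ is the sum of the modules of highest weight $2a$ with $n=a+2b$, $a,b\ge0$ and $a+b\le(p-3)/2$. The index set is then that of [GM], and our exponent of $\pi$ is the average of their exponents for $\mathcal S$ and its dual.

The bases of Theorem C are $p$-adic. The global lattices of Theorem B require an extension of scalars, and I do not claim closed formulas for their bases.

### Method

We apply $p$-adic invariant theory to $L^{\otimes n}$ and obtain norms in which the Hopf operations are bounded independently of $n$. Interpolation makes these norms self-dual. It follows that $|\tau|^n$ is bounded, so $|\tau|\le1$.

Several ingredients have precedents. Midpoints of norms go back to Goldman–Iwahori [GI]. Square-root integral forms appear in [HL], and powers of $\tau$ are used in [BCL]. The use of Steinberg modules follows Haboush [Ha]. Theorem C was suggested by the description of Verlinde categories through their Lie algebras, due to Venkatesh and to Coulembier–Etingof–Newton (see [CEN]).

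## 2. A lemma on p-adic tensors

Let $p$ be any prime. Put $K=\overline{\mathbb Q}_p$, and let $R$ be its valuation ring.

**Lemma 1.** *Let $t_1,\dots,t_k$ be tensors, each in a tensor product of copies of finite-dimensional $K$-spaces $E_1,\dots,E_s$ and their duals. Let $B>0$. Suppose that every complete contraction of $N\ge1$ of these tensors, with repetitions allowed, has absolute value at most $B^N$. Then the $E_i$ have bases in which all coordinates of all the $t_j$ have absolute value at most $B$.*

*Proof.* Choose bases, and regard $t=(t_j)$ as a vector in a representation $U$ of $G=\prod GL(E_i)$ defined over $\mathbb Z$. We use three standard facts.

(a) *Semistable reduction* [Se, Bu]. If $t$ is not in the null cone, then after a change of bases $t=\lambda u$, where $\lambda\in K^\times$, $u\in U_R$, and the reduction $\bar u$ is not in the null cone.

To recall why, scale $t$ so that homogeneous generators of the integral invariant ring take integral values, at least one of them a unit. By Seshadri's theorem, the orbit closure in the integral model has closed image in the quotient. It therefore contains a semistable point of the special fiber. By flatness, this point is the reduction of a point of the orbit.

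(b) *Steinberg modules.* Over $\overline{\mathbb F}_p$, let $\mathrm{St}_r$ be the Steinberg module of $G$, with highest weight $(p^r-1)(n-1,\dots,1,0)$ on each factor $GL_n$. For a fixed finite-dimensional module $U'$ and large $r$, the module $U'\otimes\mathrm{St}_r$ is tilting, by the tensor identity and Kempf vanishing. Since $\operatorname{Ext}^1$ vanishes between tilting modules, a given short exact sequence splits after tensoring with $\mathrm{St}_r$ for large $r$ [J]. Moreover, $\mathrm{St}_r$ is indecomposable tilting and its highest weights are $p$-regular partitions. Hence it is a direct summand of a tensor product $P$ of copies of the standard modules [BrK].

(c) *The first fundamental theorem* [DP]. In every characteristic, the invariant multilinear forms on copies of the standard modules and their duals are spanned by complete contractions.

If $t$ is in the null cone, a one-parameter subgroup drives it to zero, and we are done. Otherwise write $t=\lambda u$ as in (a). Choose a homogeneous invariant $f$ over $\overline{\mathbb F}_p$, of degree $N\geq1$, with $f(\bar u)=1$. View $f$ as an invariant linear form on $(U^{\otimes N})^{\mathfrak S_N}$.

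By (b), for large $r$ the map $f\otimes\mathrm{id}$ extends to an equivariant map $U^{\otimes N}\otimes\mathrm{St}_r\to\mathrm{St}_r$. We obtain an equivariant map $F:U^{\otimes N}\otimes P\to P$ such that $F(\bar u^{\otimes N}\otimes-)$ is a nonzero idempotent. By (c), $F$ is a linear combination of contraction maps. Lift its coefficients to $R$, obtaining $\widetilde F$.

The matrix $A=\widetilde F(u^{\otimes N}\otimes-)$ is integral and reduces to a nonzero idempotent, so its spectral radius is $1$. On the other hand, $\lambda^{Nm}\operatorname{tr}A^m$ is an $R$-linear combination of complete contractions of $Nm$ of the $t_j$. Therefore
$$|\operatorname{tr}A^m|\le(B/|\lambda|)^{Nm}.$$
In characteristic zero, $\limsup|\operatorname{tr}A^m|^{1/m}$ is the spectral radius. Thus $|\lambda|\le B$. ∎

## 3. The coend

Take $\mathcal C$ to be strict, with braiding $c$ and twist $\theta$. A *word* is a tensor product of the $X_i$ and their duals.

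Let $\mathcal G$ be a set of morphisms between words, possibly empty. A *$\mathcal G$-graph* is a ribbon graph with strands colored by simple objects and coupons in $\mathcal G$. Call $\mathcal G$ *admissible* if every closed $\mathcal G$-graph in $S^3$ has value in $\overline{\mathbb Z}$. In this section and the next we prove the following.

**Theorem 2.** *Let $\mathcal C$ be any modular category and let $\mathcal G$ be admissible. Then $\tau(M,\Gamma)\in\overline{\mathbb Z}$ for every $\mathcal G$-graph $\Gamma$ in a closed connected oriented 3-manifold $M$.*

Fix a prime $p$ and an embedding $\overline{\mathbb Q}\subset K$, and extend scalars. Since these choices are arbitrary, it suffices to prove $|\tau(M,\Gamma)|\le1$.

We use two standard properties of modular categories [BK, §3.1]. The twists of simple objects are roots of unity. The projector onto the $X_i$-isotypic part of an object is a fixed linear combination of the operators $O_j$ that encircle the object by a loop colored $X_j$. For $i=0$ this projector is $D^{-2}\sum d_jO_j$.

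### Structure maps

For the standard facts in this subsection, see [KL] or [TV, Ch. 6]. The coend $L=\bigoplus X_i^*\otimes X_i$ has universal dinatural maps $\iota_X:X^*\otimes X\to L$. Write $L^n=L^{\otimes n}$. Define
$$\begin{aligned}
\varepsilon\iota_X&=\mathrm{ev}_X,\\
\Delta\iota_X&=(\iota_X\otimes\iota_X)(1\otimes\mathrm{coev}_X\otimes1),\\
m(\iota_X\otimes\iota_Y)&=\iota_{Y\otimes X}(1\otimes c_{X,Y^*\otimes Y}),\\
T\iota_X&=\iota_X(1\otimes\theta_X^{-1}),\\
\Psi(\iota_X\otimes\iota_Y)&=(\iota_X\otimes\iota_Y)(1\otimes c_{Y^*,X}c_{X,Y^*}\otimes1).
\end{aligned}$$
Then $(L,m,\iota_{\mathbf 1},\Delta,\varepsilon)$ is a Hopf algebra in $\mathcal C$, and its antipode is likewise defined by a tangle.

Put $v=\varepsilon T$ and $\omega=(\varepsilon\otimes\varepsilon)\Psi$. Then
$$T=(1\otimes v)\Delta,\qquad \Psi=(1\otimes\omega\otimes1)(\Delta\otimes\Delta),\qquad vm=(v\otimes v)\Psi.\tag{1}$$
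The first two identities are immediate. The third follows from $\theta_{Y\otimes X}^{-1}c_{X,Y}=(\theta_Y^{-1}\otimes\theta_X^{-1})c_{Y,X}^{-1}$. Both $T$ and $\Psi$ have finite order, because the twists do.

Let $\omega_n:L^n\otimes L^n\to\mathbf 1$ consist of $n$ nested copies of $\omega$. The pairing $\omega$ is a Hopf pairing:
$$\omega(m\otimes1)=\omega_2(1\otimes1\otimes\Delta),\qquad \omega(1\otimes m)=\omega_2(\Delta\otimes1\otimes1).\tag{2}$$
By modularity it is nondegenerate. Let $\Omega$ and $\Omega_n$ be the copairings inverse to $\omega$ and $\omega_n$. Up to a nonzero scalar, $\Omega$ is obtained from two copies of the integral $\sum d_i\,\iota_{X_i}\widetilde{\mathrm{coev}}_{X_i}$ by applying coproducts, $\omega$, the antipode and braidings.

For $b:A\otimes B\to\mathbf 1$, let $\operatorname{rot}(b)=b\,c_{B,A}(\theta_B\otimes1)$ be its planar rotation, so that $\operatorname{rot}^2=\mathrm{id}$. The clasp defining $\omega$ is invariant under a half-turn of the plane. Hence
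$$\operatorname{rot}(\omega_n)=\omega_n.\tag{3}$$

For $f:L^a\to L^b$, define the transpose $f^t:L^b\to L^a$ by $\omega_b(1\otimes f)=\omega_a(f^t\otimes1)$. Equivalently,
$$f=(1\otimes\omega_a)(1\otimes f^t\otimes1)(\Omega_b\otimes1).\tag{4}$$
Transposition reverses compositions and tensor products. It exchanges $m$ and $\Delta$, exchanges the unit and counit, and takes braids to braids.

### Skein morphisms

Call $f:L^a\to L^b$ a *skein morphism* if, for all words $W_1,\dots,W_a$, the composite $f(\iota_{W_1}\otimes\dots\otimes\iota_{W_a})$ is an $R$-linear combination of morphisms
$$(\iota_{W_1'}\otimes\dots\otimes\iota_{W_b'})\,\varphi,$$
where the $W'_k$ are words and $\varphi$ is given by a $\mathcal G$-graph.

Skein morphisms are closed under composition and tensor product. They include the Hopf operations, the integral and $\omega$, by their definitions. They include braidings, twists and the $O_j$, by naturality. Thus some nonzero multiple of each $\Omega_k$ is a skein morphism. By admissibility, a skein morphism $\mathbf 1\to\mathbf 1$ lies in $R$.

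**Lemma 3.** *Consider a closed ribbon graph in $S^3$ whose strands are colored by simple objects or by $L$, and whose coupons are elements of $\mathcal G$ or skein morphisms. Its value lies in $R$.*

*Proof.* Apply Alexander's braiding trick to the $L$-colored strands. The value becomes the quantum trace of some $\Phi\in\operatorname{End}(L^k)$, represented by a diagram in which all $L$-strands run upward. This $\Phi$ is a skein morphism: push the maps $\iota_W$ upward, through crossings by naturality and through coupons by definition.

Let $P_i$ be the $X_i$-isotypic projector of $L^k$. Then
$$\operatorname{tr}(P_i\Phi^N)=\omega_k\,c_{L^k,L^k}(\theta P_i\Phi^N\otimes1)\,\Omega_k.$$
Fixed nonzero multiples of $P_i$ and $\Omega_k$ are skein morphisms, so these traces are bounded independently of $N$. They equal $d_i$ times the ordinary trace of $\Phi^N$ on $\operatorname{Hom}(X_i,L^k)$. Hence the eigenvalues of $\Phi$ on each of these spaces lie in $R$. Since $d_i\in R$, we get $\operatorname{tr}\Phi\in R$. ∎

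A *planar expression* in a list of morphisms is one built from them and identities using only composition and tensor product.

**Lemma 4.** *For some $g\ge2$ and some skein morphism $x:\mathbf 1\to L^g$, the number $\tau(M,\Gamma)$ is a planar expression in $\Delta,\varepsilon,v,\omega,\Omega,x$.*

*Proof.* Choose a Heegaard splitting of $M$ with $\Gamma$ inside one handlebody $H_g$. Isotope $\Gamma$ so that it passes through the $k$-th handle in parallel strands, forming a word $W_k$. Under $V(\Sigma_g)=\operatorname{Hom}(\mathbf 1,L^g)$, its vector is $x=(\bigotimes\iota_{W_k})\varphi$, where $\varphi$ is the rest of the graph.

For the standard splitting $S^3=H_g\cup H_g'$, the gluing pairing is $\omega_g$, and pairing with the empty $H'_g$ is $\varepsilon^{\otimes g}$. So $\tau(M,\Gamma)=\varepsilon^{\otimes g}\Theta x$, where $\Theta$ is the operator of a mapping class.

The mapping class group is generated by Lickorish's Dehn twists. A twist about a curve bounding a disk in a handlebody acts by a full twist on the strands meeting that disk. Up to inversion, the generators therefore act as follows.

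- A meridian twist acts by $T$ on one factor.
- A twist about the curve between adjacent handles acts by $\Psi^{-1}(T\otimes T)$ on two adjacent factors.
- A longitude is a meridian of $H_g'$. Its twist acts on one factor by the adjoint of $T$, which is $(1\otimes\omega)(1\otimes T\otimes1)(\Omega\otimes1)$.

Now use (1) and the finiteness of the orders of $T$ and $\Psi$. ∎

## 4. Proof of Theorem 2

Fix $g$ and $x$ as in Lemma 4. For $n\ge1$ put $Y=L^n$. The symbol $\lesssim$ denotes an inequality up to a constant **independent of $n$**.

### Step 1. Tensor powers

In a braided category, the functor $A\mapsto A^{\otimes n}$ is strong monoidal, with shuffle braids as its structure maps. Composing $f^{\otimes n}$ on both sides with these shuffles turns $f:L^a\to L^b$ into a morphism $f^{[n]}:Y^a\to Y^b$. We have
$$(ff')^{[n]}=f^{[n]}f'^{[n]},\qquad(f\otimes f')^{[n]}=f^{[n]}\otimes f'^{[n]},$$
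and $s^{[n]}=s^n$ for scalars $s$.

By naturality of the braiding, there are braids $b_1,b_2$ on $2n$ copies of $L$ with
$$\omega^{[n]}=\omega_nb_1,\qquad\Omega^{[n]}=b_2\Omega_n.\tag{5}$$
Put
$$\mathcal F_n=\{m^{[n]},\Delta^{[n]},\varepsilon^{[n]},x^{[n]},b_1,b_2\}.$$
These six morphisms and their transposes are skein morphisms. For $x$, note that $x^t=\omega_g(1\otimes x)$. Their sources and targets are powers of $Y$ with exponents independent of $n$.

### Step 2. Uniformly bounded coordinates

All computations below involve at most $2g+6$ tensor factors $Y$ at a time. For sequences $\mathbf i,\mathbf j$ of at most this length, put
$$E_i=\operatorname{Hom}(X_i,Y),\qquad V_{\mathbf i,\mathbf j}=\operatorname{Hom}(X_{\mathbf i},X_{\mathbf j}),$$
where $X_{\mathbf i}=X_{i_1}\otimes X_{i_2}\otimes\cdots$. Define $E_{\mathbf i}$ similarly. By semisimplicity,
$$\operatorname{Hom}(Y^a,Y^b)=\bigoplus_{|\mathbf i|=a,\ |\mathbf j|=b}E_{\mathbf i}^*\otimes E_{\mathbf j}\otimes V_{\mathbf i,\mathbf j}.\tag{6}$$

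Consider the following finite list of tensors on the spaces $E_i$ and $V_{\mathbf i,\mathbf j}$.

- (i) The components in (6) of the members of $\mathcal F_n$ and of their transposes.
- (ii) Composition, tensor product, identities and $\operatorname{rot}$ on the spaces $V_{\mathbf i,\mathbf j}$.
- (iii) For each $i$, the tensor $e\otimes e'\in V_{(i^*,i),\emptyset}\otimes V_{\emptyset,(i,i^*)}$, where $e$ is any nonzero pairing and $e'$ is its inverse copairing.
- (iv) The canonical isomorphisms $V_{\mathbf i,\mathbf j}\cong K$ and their inverses, when all entries of $\mathbf i,\mathbf j$ are $0$. Empty sequences are included.

We check the hypothesis of Lemma 1 with $B$ independent of $n$. Identify $\operatorname{Hom}(A,A')^*$ with $\operatorname{Hom}(A',A)$ by the quantum trace. Each listed tensor, viewed as a multilinear form, is then a constant times the value of a closed ribbon graph with one empty box for each argument. Any other coupon in this graph is a skein morphism. The constants and the numbers of boxes do not depend on $n$. For (iii) this holds because both spaces are one-dimensional.

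Contracting two arguments means inserting dual bases of $\operatorname{Hom}(A,A')$ and $\operatorname{Hom}(A',A)$ in two boxes and summing. Move the boxes next to each other. The sum is the projector of $A'\otimes A^*$ onto its trivial isotypic part, namely $D^{-2}\sum d_jO_j$. So the contraction joins the strands of the two boxes and encircles them.

A complete contraction of $N$ tensors involves $O(N)$ such operations. By Lemma 3 and the ultrametric inequality, its absolute value is at most $B^N$, with $B$ independent of $n$.

Lemma 1 now gives, for each $n$, bases in which all the listed tensors have coordinates bounded by $B$. Fix these bases of the $V_{\mathbf i,\mathbf j}$. Call a choice of bases of all the $E_i$ a *frame*, and denote the frame just obtained by $\alpha$.

Given a frame on each tensor factor $Y$ of the source and target of $f$, let $\|f\|$ be the largest absolute value of a coordinate of $f$ in (6). Subscripts will indicate the frames. By (ii) and the ultrametric inequality,
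$$\|ff'\|\lesssim\|f\|\,\|f'\|,\qquad\|f\otimes f'\|\lesssim\|f\|\,\|f'\|,\qquad\|\mathrm{id}\|\lesssim1,\tag{7}$$
whenever the frames match. The dimensions of the $E_i$ do not enter these bounds. By (i),
$$\|f\|_\alpha\lesssim1,\qquad\|f^t\|_\alpha\lesssim1\qquad(f\in\mathcal F_n).\tag{8}$$

### Step 3. The dual frame

Let $e_i$ be the chosen basis vector of the line $V_{(i^*,i),\emptyset}$, and let $e_i'$ be its inverse copairing. By (iii), the coordinate of $e_i'$ is $\lesssim1$. Since $\omega_n$ is nondegenerate, there is a frame $\beta$ with
$$\omega_n(\alpha^{i^*}_s\otimes\beta^i_t)=\delta_{st}e_i.$$
Then $\Omega_n=\sum_{i,s}(\beta_s^i\otimes\alpha_s^{i^*})e_i'$.

Write $\operatorname{rot}(e_i)=\mu_ie_{i^*}$. We have $\mu_i\mu_{i^*}=1$, so (ii) gives $|\mu_i|^{\pm1}\lesssim1$. By (3),
$$\omega_n(\beta_t^i\otimes\alpha_s^{i^*})=\delta_{st}\mu_ie_{i^*}.$$
Hence also $\Omega_n=\sum_{i,s}\mu_i^{-1}(\alpha_s^{i^*}\otimes\beta_s^i)e'_{i^*}$. These four formulas give
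$$\|\omega_n\|_{\alpha,\beta},\quad\|\omega_n\|_{\beta,\alpha},\quad\|\Omega_n\|_{\alpha,\beta},\quad\|\Omega_n\|_{\beta,\alpha}\ \lesssim\ 1.\tag{9}$$

Apply (4) to $f\in\mathcal F_n$. The pairing and copairing there are nests of a bounded number of copies of $\omega_n$ and $\Omega_n$. Give the external factors the frame $\beta$ and the factors adjacent to $f^t$ the frame $\alpha$. Then (7)–(9) give
$$\|f\|_\beta\lesssim\|f^t\|_\alpha\lesssim1.\tag{10}$$

### Step 4. The midpoint frame

Changing a frame by matrices invertible over $R$ does not change any norm. By the elementary divisor theorem we may therefore assume that $\beta_s^i=\lambda_{i,s}\alpha_s^i$ for scalars $\lambda_{i,s}\in K^\times$. Define a frame $\gamma$ by
$$\gamma_s^i=\sqrt{\lambda_{i,s}}\;\alpha_s^i.$$
Comparing coordinates one at a time gives
$$\|f\|_\gamma^2\le\|f\|_\alpha\|f\|_\beta,\qquad\|\omega_n\|_\gamma^2\le\|\omega_n\|_{\alpha,\beta}\|\omega_n\|_{\beta,\alpha},$$
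and the second inequality also holds for $\Omega_n$.

Call a morphism $f:L^a\to L^b$ *bounded* if $\|f^{[n]}\|_\gamma\lesssim1$. By (5) and (8)–(10), the morphisms $m,\Delta,\varepsilon,x,\omega,\Omega$ are bounded. By Step 1 and (7), a fixed planar expression in bounded morphisms, within our limit on tensor factors, is bounded.

### Step 5. The twist

By (1), $\Psi$ is bounded. So is $\Psi^{-1}$, which is a positive power of $\Psi$. The identity $v\otimes v=vm\Psi^{-1}$ therefore gives
$$\|v^{[n]}\otimes v^{[n]}\|_\gamma\lesssim\|v^{[n]}\|_\gamma.$$
The morphism $v^{[n]}:Y\to\mathbf 1$ is just a linear form on $E_0$. So (iv) gives
$$\|v^{[n]}\|_\gamma^2\lesssim\|v^{[n]}\otimes v^{[n]}\|_\gamma.$$
Together these inequalities show that $v$ is bounded.

By Lemma 4, the scalar $\tau(M,\Gamma)$ is bounded. In view of (iv), this means that $|\tau(M,\Gamma)|^n$ is bounded independently of $n$. Hence $|\tau(M,\Gamma)|\le1$. ∎

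## 5. Proofs of Theorems A and B

**Lemma 5.** *In a quantum group category, every finite set of morphisms between words becomes admissible after multiplication by a suitable positive integer.*

*Proof.* The simple objects are Weyl modules. Give them Lusztig's lattices, extended to $\overline{\mathbb Z}$, and give words the induced lattices. Braidings, twists, their inverses and the duality maps preserve these lattices, by the integrality of the quasi-$R$-matrix [Lu].

Each given morphism lifts to an intertwiner, since the semisimplification functor is full. A positive integer multiple of the intertwiner preserves the lattices. A closed graph with such coupons is therefore an endomorphism of the lattice $\overline{\mathbb Z}$. ∎

Theorem A follows from Theorem 2 and Lemma 5 with $\mathcal G=\emptyset$.

*Proof of Theorem B.* Let $\mathcal G$ consist of bases of the morphism spaces between words of length at most two. In the Hermitian case, add their conjugates. By semisimplicity, $\mathcal G$-graphs span all morphism spaces between words. Scale $\mathcal G$ to be admissible by Lemma 5.

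These data and the TQFT are defined over a number field $F$, with ring of integers $\mathcal O$. Let $\mathcal S(\Sigma)$ be the $\mathcal O$-span of the vectors of connected 3-manifolds with $\mathcal G$-graphs bounded by $\Sigma$. It spans $V_F(\Sigma)$, because graphs in a handlebody do. Put
$$\mathcal S^\sharp(\Sigma)=\{y\in V_F(\Sigma):(y,\mathcal S(-\Sigma))\subset\mathcal O\}.$$
This module is finitely generated, because $\mathcal S(-\Sigma)$ spans. Theorem 2 gives $\mathcal S(\Sigma)\subset\mathcal S^\sharp(\Sigma)$. Thus both are lattices of full rank.

Apply the invariant factor theorem over $\mathcal O$, and extend scalars to $\overline{\mathbb Z}$, where all ideals of $\mathcal O$ become principal. We obtain a basis $(e_s)$ of $\mathcal S(\Sigma)$ and nonzero $t_s\in\overline{\mathbb Z}$ such that $(t_s^{-1}e_s)$ is a basis of $\mathcal S^\sharp(\Sigma)$. Define
$$\Lambda(\Sigma)=\bigoplus_s\overline{\mathbb Z}\;t_s^{-1/2}e_s.$$
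This contains $\mathcal S(\Sigma)$, which proves part 1.

Suppose that a linear map sends $\mathcal S(\Sigma)$ into $\mathcal S(\Sigma')$ and $\mathcal S^\sharp(\Sigma)$ into $\mathcal S^\sharp(\Sigma')$. Let $(a_{rs})$ be its matrix in the bases $(e_s)$ and $(e'_r)$. Both $a_{rs}$ and $a_{rs}t_r'/t_s$ are integral. Their product is the square of $a_{rs}\sqrt{t_r'/t_s}$, which is therefore integral too. So the map sends $\Lambda(\Sigma)$ into $\Lambda(\Sigma')$. Applied to the identity, this shows that $\Lambda$ depends only on the pair $(\mathcal S,\mathcal S^\sharp)$.

A connected cobordism preserves $\mathcal S$. So does its adjoint, which is the same manifold read from $-\Sigma'$ to $-\Sigma$. Hence the cobordism also preserves $\mathcal S^\sharp$. This proves part 2.

Let $(e_s^*)$ be the dual basis of $V(-\Sigma)$. It is a basis of $\mathcal S^\sharp(-\Sigma)$, and $(t_se_s^*)$ is a basis of $\mathcal S(-\Sigma)$. So $\Lambda(-\Sigma)$ has the basis $(t_s^{1/2}e_s^*)$, which is dual to our basis of $\Lambda(\Sigma)$.

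In the Hermitian case, orientation reversal gives an antilinear isomorphism $y\mapsto\bar y$ from $V(\Sigma)$ to $V(-\Sigma)$. It respects $\mathcal S$ and $\mathcal S^\sharp$, hence $\Lambda$. The Hermitian form $(y,\bar y')$ is therefore unimodular. This proves part 3.

Finally, a basis of $\Lambda(\Sigma)$ is defined over a finite extension $F'$ of $F$, and all matrix entries then lie in $F'\cap\overline{\mathbb Z}$. ∎

## 6. Proof of Theorem C

Let $G$ be the adjoint group of $\mathfrak g$ in characteristic $p>2h$. We use two facts from tilting theory.

**The integral model** [GK, AP, J]. Take the quantum tilting modules over $\mathbb Z_p[\zeta]$ with weights in the root lattice $Q$. Factor out the indecomposables with highest weight outside the open fundamental alcove. The result is a ribbon category $\mathcal C_0$. Each of its objects is a direct sum of the Weyl modules $X_\lambda$ in the alcove, and $\operatorname{Hom}(X_\lambda,X_\mu)=\delta_{\lambda\mu}\mathbb Z_p[\zeta]$. Its generic fiber is the $P\mathfrak g$ category, and its reduction is the symmetric fusion category $\mathrm{Ver}_p(G)$.

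**The principal $SL_2$** [GK; CEN, Prop. 3.2.1]. Restriction to a principal $SL_2$ induces a symmetric tensor functor $\mathrm{Ver}_p(G)\to\mathrm{Ver}_p(SL_2)$. It sends $\mathfrak g$ to $\bigoplus_{i=1}^\ell V_{2e_i}$, where the $e_i$ are the exponents and $V_k$ has highest weight $k$.

The bound $p>2h$ also ensures that the adjoint module lies in the alcove and that the Killing form is nondegenerate modulo $p$. The Hopf algebra $L$ and its pairing $\omega$ are defined in $\mathcal C_0$.

Put $R_1=\mathbb Z_p[\zeta,\sqrt\pi]$ and $A=\bigoplus_{n=0}^{\nu}A_n$. Over the fraction field of $R_1$, define
$$J=\sum_n\pi^{-n/2}j_n|_{A_n}:A\longrightarrow L.$$

### Step 1. The pairing $\omega(J\otimes J)$ is unimodular over $R_1$

The braiding is symmetric modulo $\pi$, so $\omega=\varepsilon\otimes\varepsilon+\pi\omega'$ with $\omega'$ defined in $\mathcal C_0$. Schur's lemma gives $\varepsilon j=0$. Hence $\omega(j\otimes1)=\pi\partial$, where $\partial=\omega'(j\otimes1)$.

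By (2), $\omega(j_n\otimes1)$ is $\pi^n$ times the nested product of $n$ copies of $\partial$, applied after the iterated coproduct. Similarly, $\omega(1\otimes j_n)$ is divisible by $\pi^n$. Thus, for all $n,k\geq0$,
$$\pi^{\max(n,k)}\ \text{ divides }\ \omega(j_n\otimes j_k).\tag{11}$$
So $\omega(J\otimes J)$ is integral, and it is block diagonal modulo $\sqrt\pi$.

To first order in $\pi$, the double braiding is $1$ plus a unit multiple of $\pi$ times the Casimir tensor. Let $(z_a)$ and $(z^a)$ be dual bases of $\mathfrak g$ for the Killing form. The reduction $b$ of $\pi^{-1}\omega(j\otimes j)$ is then a unit multiple of
$$(y,y')\longmapsto\sum_a\operatorname{tr}(\operatorname{ad}y\operatorname{ad}z_a)\operatorname{tr}(\operatorname{ad}y'\operatorname{ad}z^a).$$
This is the Killing form, so $b$ is nondegenerate.

Expanding (2) to first order gives
$$\partial(1\otimes m)\equiv\partial(1\otimes1\otimes\varepsilon)+\partial(1\otimes\varepsilon\otimes1)\pmod\pi.$$
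Thus $\partial$ reduces to a derivation at the counit. Apply $n$ such derivations to a product of $n$ factors killed by $\varepsilon$. By the Leibniz rule, the only surviving terms are those in which each factor is differentiated exactly once. Therefore
$$\pi^{-n}\omega(j_n\otimes j_n)\equiv b^{(n)}\Big(1\otimes\sum_{\sigma\in\mathfrak S_n}\sigma\Big)\pmod\pi,$$
where $b^{(n)}$ is the nested product of $n$ copies of $b$.

The radical of this form, on either side, is the kernel of the symmetrizer. So the form is nondegenerate on the reduction of $A_n$. This proves Step 1. In particular, $J$ is a monomorphism.

### Step 2. $J$ is an isomorphism

It suffices to show $\operatorname{FPdim}A\ge\operatorname{FPdim}L$. We compute these Frobenius–Perron dimensions after reduction and restriction to the principal $SL_2$.

Put $\xi=e^{2\pi i/p}$. The Frobenius–Perron dimension of the image of a tilting $SL_2$-module is its character at $e^{\pi i/p}$. (In these two exponentials $\pi$ is the real number.) Set
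$$\delta=\prod_{\alpha>0}|1-\xi^{\operatorname{ht}\alpha}|^2.$$

The weights of the $X_\lambda$ represent the regular orbits of the shifted action of the Weyl group $\mathcal W$ on $Q/pQ$. Weyl's character formula gives
$$\operatorname{FPdim}L=\frac1{|\mathcal W|\,\delta}\sum_{\lambda\in Q/pQ}\Big|\sum_{w\in\mathcal W}\operatorname{sgn}(w)\,\xi^{\langle\lambda+\rho,w\rho^\vee\rangle}\Big|^2=\frac{p^\ell}{\delta}.$$
The last equality is Parseval's identity: the $w\rho^\vee$ define distinct characters of $Q/pQ$, since $p>h$.

The reduction of $A_n$ is isomorphic to the image of the symmetrizer on $\mathfrak g^{\otimes n}$. For a direct sum, the graded image of the symmetrizers is the tensor product of the graded images for the summands. Since $\sum_i(p-1-2e_i)=\nu$, the restriction of the reduction of $A$ contains
$$\bigotimes_{i=1}^\ell\ \bigoplus_{n=0}^{p-1-2e_i}\operatorname{Sym}^nV_{2e_i}.$$

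For each exponent $e$,
$$\sum_{n=0}^{p-1-2e}\operatorname{FPdim}(\operatorname{Sym}^nV_{2e})\,z^n=\frac{1-z^p}{\prod_{k=-e}^e(1-z\xi^k)}.$$
Indeed, the right side is a polynomial of degree $p-1-2e$. Below degree $p$ it agrees with the character series of the symmetric powers, which are tilting in that range.

Now set $z=1$. By Kostant's theorem, the number of positive roots of height $k$ equals the number of exponents that are at least $k$. Hence
$$\operatorname{FPdim}A\ge\prod_{i=1}^\ell\frac p{\prod_{k=1}^{e_i}|1-\xi^k|^2}=\frac{p^\ell}\delta.$$

### Step 3. Invariance

Identify $L$ with $A$ by $J$, and call a morphism *integral* if it is then defined over $R_1$. By Steps 1 and 2, $\omega$ and $\Omega$ are integral. Consequently, a morphism $f$ from an object of $\mathcal C_0$ to $L$ is integral as soon as $\omega(f\otimes J)$ is.

By (11), $\pi^{-n/2}j_n$ is integral on all of $\mathfrak a^{\otimes n}$, for every $n$. The maps $\iota_W$ are integral too, since $\pi^n$ divides $\omega(1\otimes j_n)$. As $m(j_a\otimes j_b)=j_{a+b}$, the product is integral, and so is the unit $j_0$. By transposition, $\Delta$ and $\varepsilon$ are integral. By (1) and finiteness of order, so are $\Psi^{\pm1}$.

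Let $\|v\|$ be the largest absolute value of a coordinate of $vJ$. The identity $v\otimes v=vm\Psi^{-1}$ gives $\|v\|^2\le\|v\|$. So $v$ is integral.

All the Dehn twist operators in the proof of Lemma 4 are therefore integral. Hence the mapping class group preserves
$$\Lambda_g=J^{\otimes g}\operatorname{Hom}_{\mathcal C_0\otimes R_1}(\mathbf 1,A^{\otimes g}),$$
and the vectors in Theorem C form a basis of $\Lambda_g$.

Describe $V(-\Sigma_g)$ by the complementary handlebody in $S^3$. The gluing pairing is then $\omega_g$. It identifies $A^{\otimes g}$ with its dual over $R_1$. Since $\mathcal C_0$ is split semisimple, it is unimodular on the trivial isotypic part, which is $\Lambda_g$.

Finally, a connected 3-manifold with boundary $\Sigma_g$ is the union of a compression body and a handlebody of some genus $g+k$ containing the given link. Its vector has the form $(1^{\otimes g}\otimes\varepsilon^{\otimes k})\Theta x$, with $\Theta$ and $x$ as in Lemma 4. All three factors are integral, so the vector lies in $\Lambda_g$. ∎
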